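\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\eps{\varepsilon}
\newcommand\Z{\mathbb{Z}}
\newcommand\LL{\mathcal{L}}
\newcommand\PP{\mathcal{P}}
\newcommand\one{\mathbf{1}}
\newcommand\st[2]{\genfrac\{\}{0pt}{}{#1}{#2}}
\renewcommand\d{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}

\title{Primes in short intervals beyond the exponent $0.52$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two type II estimates for short intervals by bounding the norms of sparse matrices indexed by primes. Combining them with a sieve based on Linnik's identity, we show that $(x-x^\theta,x]$ contains $\gg x^\theta/\log x$ primes for every $\theta>31/60=0.5166\ldots$ and every large $x$. This improves on the exponents $0.525$ of Baker, Harman and Pintz and $0.52$ of Li. The proof uses neither zero density estimates nor large value estimates of Hal\'asz type.
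\end{abstract}

\maketitle

\section{Introduction}

We introduce a method for counting products in short intervals when one of the factors is a fairly small prime. We describe its application first and then state the general estimates.

\subsection{Primes in short intervals}
Hoheisel \cite{Ho} was the first to find a $\theta<1$ for which $(x-x^\theta,x]$ contains a prime whenever $x$ is large. The Riemann hypothesis allows any $\theta>1/2$. Unconditionally, an asymptotic formula was proved for $\theta>7/12$ by Huxley \cite{Hu} and for $\theta>17/30$ by Guth and Maynard \cite{GM}.

Sieve methods, brought to the problem by Iwaniec and Jutila \cite{IJ}, give lower bounds in shorter intervals. Heath-Brown and Iwaniec \cite{HBI} reached $11/20+\eps$, Baker and Harman \cite{BH} reached $0.535$, and Baker, Harman and Pintz \cite{BHP} reached $0.525$. Li \cite{Li} refined the last argument and obtained $0.52$ after extensive computer calculations. In another direction, Matom\"aki, Merikoski and Ter\"av\"ainen \cite{MMT} obtained $39/40$ by an elementary argument, in which a sieve reduces the problem to a triple convolution. We also work with a triple convolution, and prove the following.

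\begin{theorem}\label{thm:main}
Let $31/60<\theta<1$ and let $x$ be sufficiently large in terms of $\theta$. Then
\[
\sum_{x-x^\theta<p\le x}1\ \ge\ \frac1{20}\cdot\frac{x^\theta}{\log x}.
\]
In particular, consecutive primes satisfy $p_{n+1}-p_n\ll p_n^{0.5167}$.
\end{theorem}

The improvement comes from new arithmetic information, which also makes the sieve much simpler. Apart from volumes of a few polytopes, the only numerical input consists of four values of a one-dimensional recursion.

\subsection{Type II theorems}
Throughout, $x$ is large and
\[
\LL\coloneqq\log x,\qquad T_0\coloneqq\exp(\LL^{1/3}),\qquad T_1\coloneqq T_0^{1/3}.
\]
We denote by $\PP$ the set of primes in some subinterval of $(M,2M]$, where $M\ge\exp(\LL^{3/4})$. A \emph{sequence of length $N$} is a complex sequence that is supported on $n\asymp N$ and is $O(\tau(n)^{O(1)})$.

\begin{theorem}\label{thm:mean}
Fix $r\in\mathbb N$ and $\eta,A>0$. Let $M\le N\le x$ and $T_1\le U\le x$, and let $\beta$ be a sequence of length $N$. Suppose that $H\coloneqq MN/U$ satisfies
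\[
H^r\ge x^\eta M\Big(1+\frac{M^r}{N}\Big).
\]
Then
\[
\int_{T_1\le|t|\le U}\Big|\sum_{p\in\PP}\frac1{p^{1+it}}\Big|^2\Big|\sum_n\frac{\beta(n)}{n^{1+it}}\Big|^2\d t\ll\LL^{-A}.
\]
\end{theorem}

\begin{remark}
If one bounds the sum over primes pointwise and applies the mean value theorem, as in \cite{MR}, one needs $M\le H\LL^{O(1)}$. Theorem \ref{thm:mean} allows $M$ to be almost $H^r$, provided that $M^r\le N$.
\end{remark}

Fix a smooth function $W$, supported in $[0,1]$, with $0\le W\le1.01$ and $\int W=1$. For an arithmetic function $f$ and a parameter $T$, write
\[
\langle f\rangle_U\coloneqq\sum_n\frac{f(n)}n\,UW\Big(U\log\frac xn\Big),\qquad \Delta(f)\coloneqq\langle f\rangle_T-\langle f\rangle_{T_0}.
\]
Thus $\Delta(f)$ compares the average of $f$ on an interval of length $x/T$ with its average on a much longer one.

\begin{theorem}\label{thm:tri}
Fix $r\in\mathbb N$ and $\eta,A>0$, and let $x^{1/3}\le T\le x^{1/2}$. Let $\beta,\gamma$ be sequences of lengths $N_1,N_2$, where $M\le N_1\le N_2$ and $MN_1N_2\asymp x$. Put $V\coloneqq MN_1/T$ and $K\coloneqq T/N_2$, and suppose that the following hold.
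\begin{enumerate}[({A}1)]
\item We have $V^r\ge x^\eta M(1+M^r/N_1)$.
\item Either $K\le1$, or
\[
\frac{K^2}{V}+K^4T^{11/30}\Big(\frac M{N_1}\Big)^{5/6}+\frac{K^4M^2}{N_2}\le x^{-\eta}.
\]
\end{enumerate}
Then $\Delta(\one_\PP*\beta*\gamma)\ll\LL^{-A}$.
\end{theorem}

\begin{remark}
For intervals of length $x^\theta$, the basic type II estimate of \cite{BHP} and \cite{Li} (see \cite[Lemma 9]{BHP}) requires at least that $M\le x^{4\theta-2}$ and $N_2/N_1\le x^{2\theta-1}$. At $\theta=31/60$ these exponents are $0.066\ldots$ and $0.033\ldots$. Theorem \ref{thm:tri} allows, for instance, $M=x^{0.094}$ with $N_2/N_1\le x^{0.075}$.
\end{remark}

\subsection{The sieve theorem}
Let $\one_{\mathbb P}$ be the indicator function of the primes. From Theorem \ref{thm:tri} and a mean value theorem of Watt \cite{Wa} we construct the following minorant.

\begin{theorem}\label{thm:sieve}
Let $\eps>0$ be small and fixed, and let $T=x^{29/60-\eps}$. There is a function $\rho$ such that $\rho(n)\le\one_{\mathbb P}(n)$ for $x/2<n\le x$, and
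\[
\Delta(\rho)\ll\LL^{-2},\qquad \langle\rho\rangle_{T_0}\ge\frac{0.057+o(1)}{\LL}.
\]
\end{theorem}

\section{Discussion of the proofs}

\subsection{Proof of Theorem \ref{thm:mean}}
By duality, we have to show that a certain function $G(y)$ does not concentrate near the integers. We can write $G$ both as an average of dilates $g_1(py)$ and as an average of dilates $g_2(y/q)$, with $p,q\in\PP$. After the substitution $y=zq/p$, the sum over $p$ and $q$ is a bilinear form whose matrix records whether $zq/p$ is close to an integer. This matrix does not involve $\beta$. Its row with index $p$ depends only on $z$ modulo $p$, so any $r$ rows are independent as $z$ varies, as long as $M^r\le N$. A matrix concentration inequality then bounds its norm for most $z$.

Passing from one large operator to many small ones is in the spirit of Garland's method \cite{Ga}. Traces of operators defined by primes were used by Helfgott and Radziwi{\l}{\l} \cite{HR}, and traces of a different kind by Guth and Maynard \cite{GM}.

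\subsection{Proof of Theorem \ref{thm:tri}}
Type II sums in short intervals are usually bounded by putting absolute values inside Perron's formula. We keep the oscillation of $x^{it}$. We apply the Cauchy--Schwarz inequality to the longest variable, and Theorem \ref{thm:mean} handles the resulting zero frequency. For the other frequencies, the substitution $y=zpq$ leads to a matrix that records whether $x/(zpq)$ is close to an integer. Only primes with $zp$ and $zq$ close to integers take part, so the matrix is small enough for its fourth moment to suffice. We estimate that moment with an exponent pair. This step is related to the double large sieve, as used in \cite{FI}.

\subsection{Proof of Theorem \ref{thm:sieve}}
Harman's method \cite{Ha} now lets us sift two variables simultaneously up to $x^{1/12}$. The corresponding limit in \cite[Lemma 16]{BHP} is $x^{2\theta-1}$, which here would be about $x^{1/30}$. As a result we can count nearly all products of at most six sifted numbers.

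We insert this information into a truncated form of Linnik's identity, which Heath-Brown \cite{HB} also used for short intervals. We arrange for the remainder to be nonnegative and supported on integers with at least five prime factors, and we measure the loss on the possible factorization patterns, as Ford and Maynard \cite{FM} do.

\subsection{Proof of Theorem \ref{thm:main}}
\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:sieve}]
Let $\theta=31/60+\eps$ with $\eps$ small, so that $x/T=x^\theta$. Then
\[
\frac{1.01+o(1)}{x^\theta}\sum_{x-x^\theta<p\le x}1\ \ge\ \langle\one_{\mathbb P}\rangle_T\ \ge\ \langle\rho\rangle_{T_0}+\Delta(\rho)\ \ge\ \frac{0.057+o(1)}{\LL}.
\]
This gives the claim with the constant $0.056$. Larger $\theta$ follow by subdividing the interval.
\end{proof}

\subsection{Further developments}
We have not optimized the sieve. However, the admissible exponent of $M$ in Theorem \ref{thm:tri} tends to zero as $\theta\to1/2$, so the method as it stands does not reach $1/2+\eps$. We also do not treat Linnik's problem, where a suitable analogue of Watt's theorem for characters would be needed. The recent zero-free half-plane \cite{OAI} is not used: the Vinogradov--Korobov region suffices.

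\section{Notation and preliminaries}

\subsection{Notation}
We write $e(y)=e^{2\pi iy}$, and $\|\cdot\|$ denotes the distance to $\Z$ or the operator norm of a matrix. The letters $p,q$ denote primes. The constant $\delta>0$ is sufficiently small in terms of $\eps,\eta,r$, and a bound $O(\LL^{-A})$ is asserted for every fixed $A$.

Put $\Psi(v)\coloneqq TW(Tv)-T_0W(T_0v)$. Then $\Delta(f)=\sum_nf(n)n^{-1}\Psi(\log(x/n))$, and
\begin{equation}\label{eq:Psi}
\widetilde\Psi(t)\coloneqq\int\Psi(v)e^{-itv}\d v\ll_C\min\{|t|/T_0,\ (1+|t|/T)^{-C}\}.
\end{equation}

Fix a smooth $\psi\ge0$, supported in $[-1,1]$ and positive on $[-1/2,1/2]$, with $\int\psi=1$. For $K\ge1$ put
\[
\Phi_K(y)\coloneqq K\sum_{n\in\Z}\psi(K(y-n))-1=\sum_{k\ne0}\widehat\psi(k/K)e(ky).
\]
Gallagher's inequality states that
\begin{equation}\label{eq:Sob}
|G(y_0)|^2\ll K\int_{|y-y_0|\le1/(2K)}\big(|G(y)|^2+K^{-2}|G'(y)|^2\big)\d y.
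\end{equation}
Summing it over the integers gives
\begin{equation}\label{eq:Gal}
\sum_{n\asymp N}\frac{|G(n)|^2}n\ll\int_{y\asymp N}(1+\Phi_K(y))\Big(|G(y)|^2+\Big|\frac{yG'(y)}{KN}\Big|^2\Big)\frac{\d y}y.
\end{equation}

\subsection{Standard estimates}
Let $\beta$ be a sequence of length $N\le x^2$, let $B(t)=\sum\beta(n)n^{-1-it}$, and let $1\le U\le x^2$. The mean value theorem \cite[Theorem 9.1]{IK} and Watt's theorem \cite{Wa} give, respectively,
\begin{align}
\int_{-U}^U|B(t)|^2\d t&\ll\LL^{O(1)}\frac{U+N}N,\label{eq:MVT}\\
\int_{-U}^U|\zeta(\tfrac12+it)|^4|B(t)|^2\d t&\ll x^{o(1)}\frac{U+U^{1/2}N^2}N.\label{eq:Watt}
\end{align}
The Vinogradov--Korobov zero-free region gives (see \cite[Lemma 2]{MR})
\begin{equation}\label{eq:VK}
P(t)\coloneqq\sum_{p\in\PP}p^{-1-it}\ll\LL^{-A}\qquad(T_1/2\le|t|\le2x).
\end{equation}
The exponent pair $BA^3B(0,1)=(11/30,8/15)$ (see \cite[Chapter 3]{GK}) gives, for $\phi\in[0,1]$, $\lambda\ne0$ and $F=|\lambda|/Z$,
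\begin{equation}\label{eq:pair}
\frac1Z\sum_{m\asymp Z}e\Big(\frac\lambda{m+\phi}\Big)\ll F^{11/30}Z^{-5/6}+F^{-1},
\end{equation}
where $m$ runs over an interval.

Finally, let $Y_j$ be independent positive semidefinite random $d\times d$ matrices with $\|Y_j\|\le R$ and $\|\sum_j\mathbb EY_j\|\le\mu$. The matrix Chernoff inequality \cite[Theorem 1.1]{Tr} implies that
\begin{equation}\label{eq:Chernoff}
\Pr\Big(\Big\|\sum_jY_j\Big\|\ge t\Big)\le d\,(e\mu/t)^{t/R}\qquad(t\ge e\mu).
\end{equation}

\section{A matrix estimate}

\begin{proposition}\label{prop:matrix}
Fix $r\in\mathbb N$ and let $10\le K\le M\le N\le x$. There is a $1$-periodic set $\mathcal E\subset\mathbb R$ such that
\begin{equation}\label{eq:exc}
\int_{\mathcal E\cap[0,1]}\Big(\sum_{q\in\PP}|\Phi_K(qy)|\Big)^2\d y\ll KM\LL,
\end{equation}
and such that the matrices $Q_z\coloneqq\big(\one_{z/p\notin\mathcal E}\,\Phi_K(zq/p)\big)_{p,q\in\PP}$ satisfy
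\begin{equation}\label{eq:norm}
\int_{z\asymp N}\|Q_z\|^{2r}\frac{\d z}z\ll\Big(1+\frac{M^r}N\Big)M(KM\LL)^r.
\end{equation}
\end{proposition}

\begin{proof}
Put $H=M/K$ and $\mathcal D(y)=\#\{c\in\Z:|c|\le2M,\ \|cy\|\le2/K\}$. Let $\mathcal E=\{y:\mathcal D(y)>CH\}$, where $C$ is a large constant.

\emph{The exceptional set.} The function $\mathcal D(y)$ counts the points of the unimodular lattice $\{(c,cy-j):c,j\in\Z\}$ in a symmetric box of area $16H$. If the box contains two independent lattice vectors, then $\mathcal D(y)\ll H$. So if $\mathcal D(y)\ge\lambda>CH$, all these points are multiples of one vector, and there is $1\le c\ll M/\lambda$ with $\|cy\|\ll1/(K\lambda)$. Such $y\in[0,1]$ have measure $\ll H/\lambda^2$. Summing dyadically gives $\int_{\mathcal E\cap[0,1]}\mathcal D^2\ll H\LL$. On $\mathcal E$ we have $\sum_q|\Phi_K(qy)|\ll K\mathcal D(y)$, and \eqref{eq:exc} follows.

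\emph{Independent rows.} Fix $\phi\in[0,1)$ and write $z=m+\phi$ with $m\in\Z$. The row $\xi_p$ of $Q_z$ depends only on $m\bmod p$, and
\begin{equation}\label{eq:row}
|\xi_p|^2\ll K^2H+M\ll KM.
\end{equation}
Suppose first that the residues $m\bmod p$, for $p\in\PP$, are uniform and independent. For a unit vector $v$ put $F(y)=\sum_qv_q\Phi_K(qy)$. Then
\[
\sum_p\mathbb E|\xi_p\cdot v|^2=\sum_p\frac1p\sum_{\substack{0\le m<p\\(m+\phi)/p\notin\mathcal E}}\Big|F\Big(\frac{m+\phi}p\Big)\Big|^2.
\]
Let $y=(m+\phi)/p$ be one of the points on the right. If $(m'+\phi)/p'$ is within $1/(2KM)$ of $y$ modulo $1$, then $\|(p'-p)y\|\le1/K$, and $p'$ determines $m'$. Since $y\notin\mathcal E$, there are $O(H)$ such points.

An integer $n\neq0$ has $O(\log(2|n|))$ divisors in $\PP$. Hence Parseval's identity and the Cauchy--Schwarz inequality give
\[
\int_0^1|F|^2=\sum_{n\ne0}\Big|\sum_{q\mid n}v_q\widehat\psi\Big(\frac n{qK}\Big)\Big|^2\ll K\LL,
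\qquad\text{and similarly}\qquad\int_0^1|F'|^2\ll(KM)^2K\LL.
\]
Applying \eqref{eq:Sob} with $KM$ in place of $K$, we obtain
\[
\sum_p\mathbb E|\xi_p\cdot v|^2\ll M^{-1}\cdot H\cdot KM\cdot K\LL=KM\LL.
\]
By this bound, \eqref{eq:row} and \eqref{eq:Chernoff}, the matrix $Q_z^{\mathsf T}Q_z=\sum_p\xi_p^{\mathsf T}\xi_p$ satisfies
\begin{equation}\label{eq:model}
\mathbb E\tr(Q_z^{\mathsf T}Q_z)^r\ll M(KM\LL)^r.
\end{equation}

\emph{Return to the integers.} Let $w\ge0$ be a Schwartz function that is positive on $[-1/2,1/2]$, with $\widehat w$ supported in $(-1,1)$. Put $N'=CN+(2M)^r$. Each term in the expansion of $\tr(\sum_p\xi_p^{\mathsf T}\xi_p)^r$ involves at most $r$ rows, so it is periodic in $m$ with period at most $N'$. By Poisson summation and the Chinese remainder theorem,
\[
\sum_{m\in\Z}w(m/N')\tr(Q_{m+\phi}^{\mathsf T}Q_{m+\phi})^r
\]
is exactly $N'\widehat w(0)$ times the expectation in \eqref{eq:model}. The trace is at least $\|Q_{m+\phi}\|^{2r}$, so integrating over $\phi$ gives \eqref{eq:norm}.
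\end{proof}

\section{Proof of Theorem \ref{thm:mean}}

If $N\ge U/10$, the claim follows from \eqref{eq:MVT} and \eqref{eq:VK}. Otherwise $K\coloneqq U/N=M/H$ satisfies $10\le K\le M$.

Let $\omega_0\colon\mathbb R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $\omega(t)=\omega_0(t/U)-\omega_0(2t/T_1)\ge0$. It suffices to bound
\[
J\coloneqq\int\omega|PB|^2\d t=\sum_n\frac{\overline{\beta(n)}}n\int\omega(t)|P(t)|^2B(t)n^{it}\d t.
\]
By the Cauchy--Schwarz inequality and \eqref{eq:Gal},
\begin{equation}\label{eq:J}
J^2\ll\LL^{O(1)}\max_{\omega_*}\int w(y/N)(1+\Phi_K(y))|G(y)|^2\frac{\d y}y,\qquad G(y)\coloneqq\int\omega_*|P|^2By^{it}\d t.
\end{equation}
Here $\omega_*(t)$ is $\omega(t)$ or $t\omega(t)/U$, and $w\ge0$ is a fixed smooth function of compact support in $(0,\infty)$. Since $MN\ge U$, Plancherel's theorem, \eqref{eq:MVT} and \eqref{eq:VK} give
\[
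\int|G(y)|^2\frac{\d y}y\ll\int\omega|P|^4|B|^2\d t\ll\LL^{-A}.
\]
It remains to bound the contribution $E$ of $\Phi_K$ to the integral in \eqref{eq:J}.

Define
\[
g_1(y)\coloneqq\int\omega_*PBy^{it}\d t,\qquad g_2(y)\coloneqq\int\omega_*\overline PBy^{it}\d t.
\]
Expanding one factor $\overline P$ or one factor $P$ gives
\[
G(y)=\sum_{p\in\PP}\frac{g_1(py)}p=\sum_{q\in\PP}\frac{g_2(y/q)}q.
\]
By Plancherel's theorem and \eqref{eq:MVT}, we have $\int|g_2|^2\d y/y\ll x^{o(1)}$. Using $MN\ge U$ again, we also have
\[
g_1(y)\ll x^{o(1)}\sum_{n\asymp MN}\frac1n\sum_{Y\in\{U,T_1\}}\frac Y{(1+Y|\log(y/n)|)^2}\ll x^{o(1)}.
\]
Use the first expression for $G$ and the second for $\overline G$, and substitute $y=zq/p$. This gives
\[
E=\int_{z\asymp N}\sum_{p,q\in\PP}\frac{\overline{g_2(z/p)}}p\cdot\frac{g_1(zq)}q\,\Phi_K\Big(\frac{zq}p\Big)w\Big(\frac{zq}{pN}\Big)\frac{\d z}z.
\]
By the Cauchy--Schwarz inequality and \eqref{eq:exc}, the terms with $z/p\in\mathcal E$ contribute $\ll x^{o(1)}M^{-1}(KM)^{1/2}=x^{o(1)}H^{-1/2}$. In the other terms we separate the variables in $w$ by Mellin inversion. By H\"older's inequality and \eqref{eq:norm}, they contribute
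\begin{align*}
&\ll x^{o(1)}M^{-1/2}\int_{z\asymp N}\Big(\sum_p\frac{|g_2(z/p)|^2}{p^2}\Big)^{1/2}\|Q_z\|\frac{\d z}z
\ll\frac{x^{o(1)}}M\Big(\int_{z\asymp N}\|Q_z\|^{2r}\frac{\d z}z\Big)^{1/(2r)}\\
&\ll x^{o(1)}\Big(\frac{M(1+M^r/N)}{H^r}\Big)^{1/(2r)}.
\end{align*}
Thus $E\ll x^{-\eta/(2r)+o(1)}$, and the theorem follows. \qed

\section{Proof of Theorem \ref{thm:tri}}

We have $\Delta(\one_\PP*\beta*\gamma)=\sum_m\gamma(m)g(x/m)/m$, where
\[
g(y)\coloneqq\sum_{p\in\PP}\frac{b(y/p)}p,\qquad b(y)\coloneqq\sum_n\frac{\beta(n)}n\Psi\Big(\log\frac yn\Big).
\]
If $K\le1$, redefine $K=1$. By the Cauchy--Schwarz inequality and \eqref{eq:Gal}, it suffices to prove that
\begin{equation}\label{eq:goal}
\int(1+\Phi_K(x/y))|g(y)|^2\frac{\d y}y\ll\LL^{-A},
\end{equation}
and the same with $\Psi'/T$ in place of $\Psi$. The argument below applies to both kernels.

By Plancherel's theorem, \eqref{eq:Psi}, (A1) and Theorem \ref{thm:mean} with $U=Tx^\delta$,
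\[
\int|g(y)|^2\frac{\d y}y\ll\int|\widetilde\Psi PB|^2\d t\ll\LL^{-A}.
\]
This settles the case $K=1$. Now let $K>1$, and put
\[
K_1\coloneqq T/N_1=M/V,\qquad K'\coloneqq Kx^\delta,\qquad Z\coloneqq N_1/M.
\]
Then $K_1>1$, and $K'<M/4$ by (A2). With a negligible error we truncate the Fourier series of $\Phi_K$ to $0<|k|\le K'$, and we call the resulting real function $\Phi$. We must bound the contribution of $\Phi$ to \eqref{eq:goal}.

Write $b=b^\sharp-b^\flat$ and $g=g^\sharp-g^\flat$, according to the terms with $T$ and with $T_0$ in the kernel. Both $b^\sharp$ and $b^\flat$ are supported on $y\asymp N_1$, and for some constant $C$,
\begin{equation}\label{eq:b}
b^\sharp(y)\ll x^{o(1)}K_1\one_{\|y\|\le C/K_1},\qquad b^\flat(y)\ll x^{o(1)}.
\end{equation}

\subsection*{Contribution from $g^\flat$}
We can write $g^\flat(y)=\int c(t)y^{it}\d t$ with $\int|c|\ll x^{o(1)}$. In each term of $|g|^2$ that contains $g^\flat$, insert this formula and expand the other factor as a sum over $p$. By \eqref{eq:b} and the Cauchy--Schwarz inequality, these terms contribute
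\[
\ll x^{o(1)}K_1^{1/2}\sup_t\Big(\int_{y\asymp MN_2}\Big|\sum_{p\in\PP}p^{-1+it}\Phi(y/p)\Big|^2\frac{\d y}y\Big)^{1/2}.
\]
The frequencies $k/p$ are distinct and $\gg M^{-2}$ apart, and $MN_2\ge M^2$. So the integral is $\ll K'/M$, and the contribution is $\ll x^{o(1)}(K'/V)^{1/2}$. This is acceptable by (A2).

\subsection*{Contribution from $|g^\sharp|^2$}
Substituting $y=zpq$, we find that this contribution is
\[
E=\int_{z\asymp Z}\sum_{p,q\in\PP}\frac{\overline{b^\sharp(zp)}}p\cdot\frac{b^\sharp(zq)}q\,\Phi\Big(\frac x{zpq}\Big)\frac{\d z}z.
\]
Write $z=m+\phi$ with $m\in\Z$ and $\phi\in[0,1)$. By \eqref{eq:b}, both primes lie in
\[
\mathcal V_\phi\coloneqq\{p\in\PP:\|p\phi\|\le C/K_1\},
\]
a set which does not depend on $m$. Let $v=v(\phi)$ be its size, and let $Q'_z$ be the real symmetric matrix $(\Phi(x/(zpq)))_{p,q\in\mathcal V_\phi}$. Then
\begin{equation}\label{eq:E}
E\ll\frac{x^{o(1)}}{V^2}\int_0^1v(\phi)\Big(\frac1Z\sum_{m\asymp Z}\tr (Q'_{m+\phi})^4\Big)^{1/4}\d\phi.
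\end{equation}
Two given distinct primes both lie in $\mathcal V_\phi$ for a set of $\phi$ of measure $\ll K_1^{-2}+(K_1M)^{-1}$. As $V\ge1$, this gives
\begin{equation}\label{eq:v}
\int_0^1v(\phi)^2\d\phi\ll V^2.
\end{equation}

The trace in \eqref{eq:E} is a sum, with bounded coefficients, of the terms $e(x\lambda/(m+\phi))$, where
\[
\lambda=\frac{k_1}{p_1p_2}+\frac{k_2}{p_2p_3}+\frac{k_3}{p_3p_4}+\frac{k_4}{p_4p_1},\qquad p_i\in\mathcal V_\phi,\quad0<|k_i|\le K'.
\]
If $\lambda\ne0$, then $M^{-4}\ll|\lambda|\ll K'M^{-2}$, so $N_2/M^2\ll x|\lambda|/Z\ll Tx^\delta$. By \eqref{eq:pair} and (A2), these terms contribute $\ll v^4x^{-\eta/2}$ to the average over $m$.

The equation $\lambda=0$ reads
\[
p_3(k_1p_4+k_4p_2)+p_1(k_2p_4+k_3p_2)=0.
\]
Suppose that $p_2\ne p_4$, and choose $p_2,p_3,p_4,k_1,k_4$. Since $K'<M/4$, the integer $k_1p_4+k_4p_2$ is nonzero and $O(M^2)$. The prime $p_1$ divides it or equals $p_3$, so there are $O(1)$ choices for $p_1$. Then $k_2,k_3$ are determined. This gives $O(v^3K'^2)$ solutions, and the case $p_1\ne p_3$ is symmetric. If $p_1=p_3$ and $p_2=p_4$, then $\sum k_i=0$, which gives $O(v^2K'^3)$ solutions.

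Inserting these bounds into \eqref{eq:E} and using \eqref{eq:v}, we obtain
\[
E\ll x^{o(1)}\Big(\frac{K'^2}V+\frac{K'^3}{V^2}+x^{-\eta/2}\Big)^{1/4}\ll x^{-\eta/10}.
\]
This proves \eqref{eq:goal}. \qed

\section{Products of rough numbers}

From now on
\[
X\coloneqq x^{1/60},\qquad T=X^{29}x^{-\eps}.
\]
The \emph{size} of an integer $n$ is $\log n/\log X$. We call $n$ \emph{rough} if $n>1$ and $n$ has no prime factor $\le X^5$. The next two lemmas remain valid if the lengths are changed by factors $x^{O(\delta)}$, since each inequality used has a fixed power of $x$ to spare.

\begin{lemma}[Type II sums]\label{le:II}
Let $M=X^\mu$, and let $\beta,\gamma$ have lengths $X^{\nu_1},X^{\nu_2}$, where $\mu+\nu_1+\nu_2=60$. Then $\Delta(\one_\PP*\beta*\gamma)\ll\LL^{-A}$ in each of the following cases:
\begin{enumerate}[(i)]
\item $\mu\le5$ and $\nu_1,\nu_2\le30$;
\item $5\le\mu\le5.65$ and $|\nu_1-\nu_2|\le4.5$.
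\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\nu_1\le\nu_2$. Put $\kappa=29-\nu_2$, so that $K=X^\kappa x^{-\eps}$ and $V=X^{2+\kappa}x^\eps$ in Theorem \ref{thm:tri}. In case (i) we have $2+\kappa\ge1$ and $\nu_1\ge25$, so (A1) holds with $r=5$. In case (ii) we have $2+\kappa\ge\mu/2-1.25\ge\mu/4$ and $\nu_1>24>4\mu$, so (A1) holds with $r=4$.

In both cases $\kappa\le\mu/2-1\le1.825$. The three terms in (A2) are at most $X$ raised to the powers
\[
\kappa-2,\qquad\tfrac{19}6\kappa+\tfrac53\mu-\tfrac{76}5\le-\tfrac1{240},\qquad5\kappa+2\mu-29,
\]
and all three are negative.
\end{proof}

The next lemma is a standard consequence of Watt's theorem (compare \cite{BHP}).

\begin{lemma}[Type I sums]\label{le:I}
Let $I_j\subset[K_j,2K_j]$ be intervals with $K_j\ll x^{2/3}$. Let $\beta,\gamma$ have lengths $Y\le X^{7.75}$ and $N\le X^{30}$, where $K_1K_2YN\asymp x$. Then $\Delta(\one_{I_1}*\one_{I_2}*\beta*\gamma)\ll\LL^{-A}$.
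\end{lemma}

\begin{proof}
Let $F_1,F_2,B,C$ be the four Dirichlet polynomials at $1+it$, and let $U=Tx^\delta$. By Fourier inversion and \eqref{eq:Psi}, it suffices to bound $\int_{T_1\le|t|\le U}|F_1F_2BC|\d t$. Perron's formula, truncated at height $|t|/2$, gives
\[
F_j(t)\ll\frac{\mathcal Z(t)}{K_j^{1/2}}+\frac\LL{|t|},\qquad\mathcal Z(t)\coloneqq1+\int_{|u|\le|t|/2}\frac{|\zeta(\frac12+it+iu)|}{1+|u|}\d u.
\]
By H\"older's inequality, \eqref{eq:MVT} and \eqref{eq:Watt}, the product of the two first terms contributes
\[
\ll x^{-1/2+o(1)}(U+U^{1/2}Y^2)^{1/2}(U+N)^{1/2}\ll x^{-\eps/5}.
\]
The product of the two second terms contributes $\ll\LL^{O(1)}/T_1$. For the mixed terms we split dyadically in $t$ and use the second moment of $\zeta$ together with \eqref{eq:MVT} for $BC$. They contribute $\ll\LL^{O(1)}(T_1^{-1/2}+\max_j(K_j/x)^{1/2})$.
\end{proof}

A \emph{threshold condition} on a tuple $(n_1,\dots,n_j)$ is an inequality $\prod_{i\in I}n_i\le X^c$, with $c\in[5,30]$ fixed.

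\begin{proposition}\label{prop:rough}
Let $j\le6$, and let $\mathcal C$ be a set of $j$-tuples of rough numbers defined by a fixed Boolean combination of threshold conditions. Suppose that every tuple in $\mathcal C$ with product at most $x$ has the following property: after deleting at most two entries, and possibly one further entry that is $\le X^{7.75}$, the remaining entries have product $\le X^{30}$.

Let $f(n)$ be the number of tuples in $\mathcal C$ with product $n$. Then $\Delta(f)\ll\LL^{-2}$.
\end{proposition}

\begin{proof}
We shall use Shiu's bound \cite{Sh} in the form
\begin{equation}\label{eq:Shiu}
\langle\tau^C\one_{d\,\mid\,\cdot}\rangle_U\ll\LL^{O_C(1)}\tau(d)^C/d\qquad(d\ll x^{1/2},\ U\in\{T,T_0\}).
\end{equation}
Partition $\mathcal C$ according to the first valid choice of deleted entries. This only adds threshold conditions. We may then write $n=n_1n_2wm$, where $w\le X^{7.75}$ and $m\le X^{30}$, and absent variables equal $1$.

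Put $z_0=\exp(\LL^{9/10})$. We detect that $n_1,n_2$ are rough by imposing $n_i>X^5$ and summing $\mu(d_i)\mu(e_i)$ over $n_i=k_id_ie_i$. Here the prime factors of $d_i$ lie in $(z_0,X^5]$, and those of $e_i$ are at most $z_0$.

If $l\coloneqq n/k_i\le X^{20}$, then the threshold conditions do not restrict $k_i$. Comparing the sum over $k_i$ with its integral, which vanishes, gives
\[
\sum_{k}\frac1{kl}\Psi\Big(\log\frac x{kl}\Big)\ll\frac Tx.
\]
So these terms are negligible, and we may impose $n/k_i>X^{20}$.

If $e_i>x^\delta$, then $n$ has a $z_0$-smooth divisor in $(x^\delta,x^\delta z_0]$. By \eqref{eq:Shiu} and Rankin's trick, such terms contribute $\ll\LL^{O(1)}\exp(-\delta\LL^{1/10})$. So we may impose $e_i\le x^\delta$.

We split the remaining terms into two classes. In the first, $md_1d_2\le X^{30}$. In the second, $md_1d_2>X^{30}$. In that case multiply $m$ successively by the primes of $d_1$ and then by those of $d_2$, each in decreasing order, and let $p$ be the prime at which the product first exceeds $X^{30}$. Write the relevant $d_i$ as $d'pd''$, where $d'$ consists of the primes larger than $p$. The variables then group as $n=pn'n''$ with $n'\le X^{30}<n'p$, and hence $n''\le X^{30}$.

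Now split the range of each variable into intervals $(y,(1+\LL^{-B})y]$. In each resulting box, evaluate the threshold conditions at a corner, and replace $p$ by an endpoint of its interval in the conditions on $d'$ and $d''$. This affects only integers $n$ of two kinds: those with a divisor within a factor $1+O(\LL^{-B})$ of a threshold, and those divisible by a product $pp'$ of primes in $(z_0,X^5]$ from the same interval. By \eqref{eq:Shiu}, the error is $\ll\LL^{O(1)-B}$, which is acceptable for a large fixed $B$.

The variables in each box are now independent. Lemma \ref{le:I} applies to the first class, with the factors $k_1$, $k_2$, $w$ and $md_1d_2e_1e_2$. Lemma \ref{le:II}(i) applies to the second class. There are $\LL^{O(B)}$ boxes, so the claim follows.
\end{proof}

\section{The sieve}

Call a prime \emph{small} if its size is in $(5,7.75]$, and \emph{large} if its size exceeds $7.75$. Let $R$ and $S$ be the indicator functions of the rough numbers and of the small primes. Note that $S$ is the restriction of $R$ to $n\le X^{7.75}$.

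Let $\ell(y)\coloneqq\sum_{i=1}^4(-1)^{i-1}(y-1)^i/i$. Define coefficients $c_{ij}$ and a function $\rho_1$ by
\[
\ell(e^{-s}(1+r))=\sum_{i\le4}\sum_{j\ge0}c_{ij}r^is^j,\qquad\rho_1\coloneqq\sum_{i+j\le6}c_{ij}R^{*i}*S^{*j}.
\]
Let $\mathcal G$ be the set of $5$-tuples of rough numbers such that all entries exceed $X^{7.75}$, at most one exceeds $X^{15.5}$, and some three have product $\le X^{30}$. Put $\lambda\coloneqq S*R-\frac12S*S$ and
\[
\rho_2(n)\coloneqq\frac{16}{5!}\sum_{\substack{(n_1,\dots,n_5)\in\mathcal G\\n_1\cdots n_5=n}}\Big(1-\sum_{i=1}^5\lambda(n_i)\Big).
\]
Both $\rho_1$ and $\rho_2$ are supported on rough numbers and are bounded for $n\le x$.

\begin{lemma}\label{le:regular}
We have $\Delta(\rho_1),\Delta(\rho_2)\ll\LL^{-2}$.
\end{lemma}

\begin{proof}
We check the hypothesis of Proposition \ref{prop:rough}. Each term of $\rho_1$ counts tuples with at most six entries, of which at most four exceed $X^{7.75}$. Pad the tuple with ones and order it as $n_1\ge\dots\ge n_6$. Delete $n_1,n_2,n_5$. The remaining product satisfies $n_3n_4n_6\le n_1n_2n_5$, so it is at most $X^{30}$.

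For the first term of $\rho_2$, delete the two entries outside a triple with product $\le X^{30}$. In the other terms, one entry is split into a small prime and a rough cofactor. If that entry belongs to the triple, nothing changes. If not, delete the small prime as the further entry.
\end{proof}

Let $n\in(x/2,x]$ be squarefree and rough, with $a$ small and $b$ large prime factors, and put $k=a+b$. Then $5a+7.75b<60$, so $k\le11$. Define
\[
D(n)\coloneqq\one_{\mathbb P}(n)-\rho_1(n)-\rho_2(n),
\]
and put $D(n)=0$ for all other $n$.

\begin{lemma}\label{le:D}
We have $D(n)\ge0$. Moreover, the following hold.
\begin{enumerate}[(i)]
\item If $k\le4$, or if $k\le6$ and $a\ge1$, then $D(n)=0$.
\item If $(a,b)=(0,5)$, then $D(n)$ is $8$ when the prime factors form a tuple in $\mathcal G$, and is $24$ otherwise.
\item If $(a,b)=(0,6)$, then $D(n)\le240$, and $D(n)\le80$ when all prime factors are $\le X^{15.5}$.
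\item If $(a,b)=(0,7)$, then $D(n)\le1560$.
\item If $a\ge1$ and $k=7,8,9,10,11$, then $D(n)$ is at most $720$, $15120$, $3.4\cdot10^5$, $8\cdot10^6$, $6\cdot10^7$, respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The values of $\rho_1$.} We write $\st ki$ for the Stirling numbers of the second kind. On squarefree numbers, convolution with $\sum_j(-S)^{*j}/j!$ sifts out the small primes. So without the restriction $i+j\le6$, the sum defining $\rho_1(n)$ would vanish for $a\ge1$, and for $a=0$ it would equal
\[
\sum_{i=1}^4(-1)^{i-1}(i-1)!\st ki=\one_{k=1}-24\st{k-1}4.
\]
The restriction has no effect if $k\le6$ or $a=0$. In particular, for $a=0$ and $k=5,6,7$ we get $-\rho_1(n)=24,240,1560$.

Now let $k\ge7$. Write $\ell(y)=\sum_m\ell_my^m$ and $e_{ij}=(-1)^jj!c_{ij}=\sum_m\ell_mm^j\binom mi$. Then
\[
\rho_1(n)=\sum_{j\le5}(-1)^j\binom aj\sum_{1\le i\le6-j}e_{ij}\,i!\st{k-j}i.
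\]
For $j\le2$, the inner sum is $\sum_m\ell_mm^k=-24\st{k-1}4$. The other coefficients are $e_{13}=0$, $e_{23}=-12$, $e_{33}=-28$, $e_{14}=-24$, $e_{24}=-108$ and $e_{15}=-240$. Hence
\begin{align*}
-\frac{\rho_1(n)}{24}={}&\st{k-1}4\frac{(a-1)(a-2)}2-\Big(\st{k-3}2+7\st{k-3}3\Big)\binom a3\\
&+\Big(1+9\st{k-4}2\Big)\binom a4-10\binom a5.
\end{align*}
This vanishes for $a=1,2$. Its values for $a\ge3$ and $5a+7.75b<60$ are as follows.
\[
\begin{array}{c|c|l}
k&a&-\rho_1(n)/24\\\hline
7&3,\dots,7&16,\ 27,\ 30,\ 30,\ 30\\
8&3,\dots,8&160,\ 354,\ 510,\ 600,\ 630,\ 630\\
9&4,\dots,9&2595,\ 4266,\ 5770,\ 6930,\ 7665,\ 7980\\
10&7,\dots,10&50190,\ 60690,\ 69300,\ 75600\\
11&10,\ 11&517860,\ 580860
\end{array}
\]

\emph{The case $a=0$.} Here $\rho_2(n)/16$ is the number of partitions of the prime factors into five blocks whose products form a tuple in $\mathcal G$. This gives the claims for $k\le5$.

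For $k=6$, a partition amounts to a choice of a pair of primes, so $\rho_2(n)\le16\cdot15=240$. Suppose that all primes are $\le X^{15.5}$. Two disjoint pairs extend to complementary triples, one of which has product $\le X^{30}$. So the pairs that are not counted meet each other, and there are at most five of them. Hence $\rho_2(n)\ge160$, proving (iii).

For $k=7$, a partition with two pairs has two entries exceeding $X^{15.5}$. Thus $0\le\rho_2(n)\le16\binom73<1560$, proving (iv). In all these cases $D(n)\ge0$.

\emph{The case $a\ge1$.} Let $m>X^{7.75}$ divide $n$. If $m$ has no small prime factor, then $\lambda(m)=0$. Otherwise $\lambda(m)=1$ if $m$ has two prime factors, and $\lambda(m)$ is the number of its small prime factors if it has more. So each partition contributes $16(\sum_i\lambda(n_i)-1)\ge0$ to $-\rho_2(n)$, and it contributes zero if $k\le6$. Together with the table, this proves $D(n)\ge0$ and (i).

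For (v), note that the singleton blocks must be large primes, and that $\sum_i\lambda(n_i)\le a$. Counting partitions by their singletons gives
\[
-\frac{\rho_2(n)}{16}\le
\begin{cases}
\min\{a-1,2\}\binom b4+3\min\{a-1,1\}\binom b3&\text{if }k=7,\\[2pt]
\min\{a-1,3\}\big(\binom b4+10\binom b3+15\binom b2\big)&\text{if }k=8,\\[2pt]
5\big(\binom b4+25\binom b3+105\binom b2+105b\big)\le9150&\text{if }k=9,\\[2pt]
(k-1)\st k5&\text{if }k=10,11.
\end{cases}
\]
Adding these bounds to those in the table gives (v).
\end{proof}

Call $n$ \emph{balanced} if $7\le k\le9$, its least prime factor has size at most $5.65$, and its other prime factors can be divided into two groups whose total sizes differ by at most $4.5$.

\begin{lemma}\label{le:balanced}
There is a set $\mathcal B$, containing all balanced numbers, with $\Delta(D\one_{\mathcal B})\ll\LL^{-2}$.
\end{lemma}

\begin{proof}
Split the $k$ prime variables into boxes as in the proof of Proposition \ref{prop:rough}. Let $\mathcal B$ consist of the products coming from those boxes that contain the factorization of a balanced number. The value $D(n)$ is determined by threshold conditions on the prime factors. So by \eqref{eq:Shiu} we may treat it as constant on each box, and allow repeated primes, with an acceptable error. Lemma \ref{le:II}(ii) applies to each box.
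\end{proof}

\section{Proof of Theorem \ref{thm:sieve}}

Take $\rho\coloneqq\mu^2(\rho_1+\rho_2)+D\one_{\mathcal B}$. On $(x/2,x]$ we have
\[
\rho=\one_{\mathbb P}-D(1-\one_{\mathcal B})\le\one_{\mathbb P}.
\]
Rough numbers that are not squarefree contribute $\ll X^{-5}+Tx^{-1/2}$ to our averages. Hence Lemmas \ref{le:regular} and \ref{le:balanced} give $\Delta(\rho)\ll\LL^{-2}$. Since $\langle\one_{\mathbb P}\rangle_{T_0}\sim1/\LL$, it remains to prove that
\begin{equation}\label{eq:loss}
\LL\,\langle D(1-\one_{\mathcal B})\rangle_{T_0}\le0.943+o(1).
\end{equation}

\subsection{Densities}
Let $u_1\ge\dots\ge u_k$ be the sizes of the prime factors of $n$, and let $\Omega$ be a polytope in the hyperplane $\sum u_i=60$. By the prime number theorem with the classical error term, the integers whose sizes lie in $\Omega$, after rescaling by $1+o(1)$, have long average $(\mathfrak m(\Omega)+o(1))/\LL$. Here
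\begin{equation}\label{eq:m}
\mathfrak m(\Omega)\coloneqq60\int_\Omega\frac{\d u_2\cdots\d u_k}{u_1\cdots u_k}\le\frac{60\operatorname{vol}\Omega}{\min_\Omega u_1\cdots u_k}.
\end{equation}
The product $u_1\cdots u_k$ is log-concave, so its minimum is attained at a vertex. It is always at least $5^{k-1}(65-5k)$.

Put $g_j=u_j-u_{j+1}$ for $j<k$. The region where $u_k>\sigma$ and $g_j>d_j$ for all $j<k$ has volume $v_k(60-k\sigma-\sum_jjd_j)$, where
\[
v_k(s)\coloneqq\frac{\max\{s,0\}^{k-1}}{k!\,(k-1)!}.
\]
We also have $\mathfrak m(\{u_k>\sigma\})=c_k(60/\sigma)$, where the $c_k$ satisfy the Buchstab recursion
\[
c_1(v)=1,\qquad c_k(v)=\int_{k-1}^{v-1}c_{k-1}(t)\frac{\d t}t\qquad(v\ge k).
\]
Numerical quadrature gives
\begin{equation}\label{eq:c}
\begin{aligned}
c_5(60/7.75)&<0.0212,&c_6(60/7.75)&<3.6\cdot10^{-4},\\
c_7(60/5.65)&<4.8\cdot10^{-4},\qquad&c_8(60/5.65)&<5.6\cdot10^{-6}.
\end{aligned}
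\end{equation}
The four values are approximately $0.0207$, $3.4\cdot10^{-4}$, $4.7\cdot10^{-4}$ and $5.4\cdot10^{-6}$.

\subsection{Five or six prime factors}
By Lemma \ref{le:D}(i) we may assume that $u_k>7.75$. Let $k=5$. A tuple outside $\mathcal G$ has $u_2>15.5$ or $u_1+u_2<30$. The first region has volume at most $10v_5(5.75)<3.8$, and on it the product exceeds $153000$.

For the second region put $g_5=u_5-7.75$ and $y_j=jg_j/21.25$, so that $y$ ranges over the standard simplex. The condition becomes $\sum a_jy_j<t$, with $(a_j)=(1,1,\frac23,\frac12,\frac25)$ and $t=\frac{58}{85}$. The proportion of the simplex satisfying it is
\[
\sum_{j:\,a_j<t}\frac{(t-a_j)^4}{\prod_{i\ne j}(a_i-a_j)}<0.397.
\]
So the volume is less than $0.397v_5(21.25)<28.2$. Among the nine vertices, the product is least at $(15.5,14.5,14.5,7.75,7.75)$, where it exceeds $195000$. Hence $k=5$ contributes to \eqref{eq:loss} at most
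\[
8\cdot0.0212+16\cdot60\Big(\frac{3.8}{153000}+\frac{28.2}{195000}\Big)<0.333.
\]

For $k=6$, the region $u_1>15.5$ has
\[
\mathfrak m\le\frac{60\cdot6v_6(5.75)}{21.25\cdot7.75^5}<4.5\cdot10^{-5}.
\]
So $k=6$ contributes at most $80\cdot3.6\cdot10^{-4}+160\cdot4.5\cdot10^{-5}=0.036$.

\subsection{Seven or eight prime factors}

\begin{lemma}\label{le:unbalanced}
The unbalanced tuples with $5<u_k\le5.65$ have $\mathfrak m<8.2\cdot10^{-5}$ if $k=7$, and $\mathfrak m<2.6\cdot10^{-6}$ if $k=8$.
\end{lemma}

\begin{proof}
\emph{Case 1: $g_j>4.5$ for some $2\le j\le k-2$.} Then $u_2>9.5$. For $k=8$, the volume is at most $v_8(11)+v_8(6.5)+v_8(2)<0.0984$, and the product is at least $20.5\cdot9.5\cdot5^6$. So $\mathfrak m<1.95\cdot10^{-6}$.

For $k=7$, the tuples with $g_4>4.5$ or $g_5>4.5$ have volume at most $v_7(7)+v_7(2.5)$. For the others, each of the sums $\pm g_1\pm g_3\pm g_5$ exceeds $4.5$ in absolute value, so $|g_1-g_3|>4.5$. There are three possibilities:
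\begin{itemize}
\item $g_3>g_1+4.5$, with volume $\frac14v_7(11.5)$;
\item $g_1>g_3+4.5$ and $g_2>4.5$, with volume $\frac34v_7(11.5)$;
\item $g_1>g_3+4.5$ and $g_3>4.5$, with volume at most $v_7(2.5)$.
\end{itemize}
The total volume is less than $0.671$, and the product is at least $25.5\cdot9.5\cdot5^5$. So $\mathfrak m<5.32\cdot10^{-5}$.

From now on assume that $g_2,\dots,g_{k-2}\le4.5$, and put $h=(55.5-u_k)/2<25.25$. Since the tuple is unbalanced, each $I\subset\{1,\dots,k-1\}$ is either \emph{light}, meaning $\sum_{i\in I}u_i<h$, or \emph{heavy}, meaning $\sum_{i\in I}u_i>h+4.5$. The complement of a heavy set is light. Moving one index at a time, we see that subsets of $\{2,\dots,k-1\}$ with the same cardinality are all light or all heavy.

\emph{Case 2: the $4$-element subsets are light.} Applied to $\{2,3,4,5\}$, this gives
\[
g_2+2g_3+3g_4+4(g_5+\dots+g_{k-1})+4.5(u_k-5)<5.25.
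\]
The volume is at most $5.25^6/(6!\cdot432)$ for $k=7$ and $5.25^7/(7!\cdot1728)$ for $k=8$. So $\mathfrak m<8.7\cdot10^{-6}$ and $\mathfrak m<3.9\cdot10^{-7}$, respectively.

\emph{Case 3: the $4$-element subsets are heavy.} For $k=8$, the set $\{1,2,3\}$ is then light, which gives
\[
4g_1+8g_2+12g_3+9g_4+6g_5+3g_6<11.75.
\]
The volume element is $\frac17\d g_1\cdots\d g_6\d u_8$. So the volume is at most $0.65\cdot11.75^6/(7\cdot6!\cdot62208)$, and $\mathfrak m<1.7\cdot10^{-7}$.

For $k=7$, the set $\{4,5,6\}$ cannot be heavy, so $\{2,3,4\}$ is light. As $\{3,4,5,6\}$ is heavy, we get
\[
3u_6+g_2+2g_3+3g_4+3g_5<h,\qquad4u_6+g_3+2g_4+3g_5>h+4.5.
\]
These confine $u_6$ to an interval of length at most $(11.75-4g_2-5g_3-6g_4-3g_5)/12$. So the volume is at most $0.65\cdot11.75^5/(12\cdot5!\cdot360)<0.281$. Also $u_3>(h+4.5)/4>7.35$, so the product is at least $25.3\cdot7.35^2\cdot5^4$, and $\mathfrak m<1.98\cdot10^{-5}$.

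Adding the three cases proves the lemma.
\end{proof}

For $k=7$, the tuples with $a=0$ contribute at most $1560\cdot60v_7(5.75)/7.75^7<0.001$. By Lemma \ref{le:D}, Lemma \ref{le:unbalanced} and \eqref{eq:c}, the contributions of $k=7$ and $k=8$ to \eqref{eq:loss} are therefore at most
\[
0.001+720(4.8\cdot10^{-4}+8.2\cdot10^{-5})<0.406
\]
and
\[
15120(5.6\cdot10^{-6}+2.6\cdot10^{-6})<0.124.
\]

\subsection{Nine or more prime factors}
Let $k=9$. If $g_1,g_3,g_5,g_7\le4.5$, then some choice of signs gives $|g_1\pm g_3\pm g_5\pm g_7|\le4.5$. So an unbalanced tuple has $u_9>5.65$, or one of these four gaps exceeds $4.5$. Hence the unbalanced tuples have
\[
\mathfrak m\le\frac{60v_9(9.15)}{14.8\cdot5.65^8}+\frac{60(v_9(10.5)+v_9(1.5))}{20\cdot5^8}<9.1\cdot10^{-8},
\]
and by Lemma \ref{le:D}(v) they contribute less than $0.031$. For $k=10$ and $k=11$ we count all tuples, and the contribution is at most
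\[
8\cdot10^6\cdot\frac{60v_{10}(10)}{15\cdot5^9}+6\cdot10^7\cdot\frac{60v_{11}(5)}{10\cdot5^{10}}<0.013.
\]

Since
\[
0.333+0.036+0.406+0.124+0.031+0.013=0.943,
\]
this proves \eqref{eq:loss}, and with it Theorem \ref{thm:sieve}. \qed

\end{document}
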